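\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rem*}{Remark}
\def\cat#1{\ensuremath{\mathrm{CAT}(#1)}}
\def\C{\mathscr{C}}
\def\F{\mathscr{F}}
\def\R{\mathbf{R}}
\def\p{\partial}
\def\se{\subseteq}
\def\epsi{\varepsilon}
\def\fhi{\varphi}
\def\ro{\varrho}
\def\dd{\,\mathrm{d}}
\def\lip{\mathrm{Lip}}

\begin{document}
\title[Superrigidity and convex functions]{Superrigidity for arbitrary irreducible lattices\\ and convex functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Monod's superrigidity theorem for reduced actions on \cat0 spaces applies to irreducible lattices that are either uniform, or square-integrable and weakly cocompact. We prove it for \emph{every} irreducible lattice in a product of locally compact groups, provided the space has at least one point at infinity. It follows that the finite-dimensional superrigidity theorems of Caprace--Monod and Caprace--Lytchak hold for all irreducible lattices. The proof uses convex functions in place of $L^2$ maps. Appendix~A treats commensurators of arbitrary lattices. Appendix~B shows that weak cocompactness is superfluous even when the boundary is empty.
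\end{abstract}
\maketitle

\section{Introduction}

\subsection{Superrigidity}
Margulis' superrigidity theorem~\cite{Margulis} makes no distinction between uniform and non-uniform lattices. Its geometric generalization to products of arbitrary groups, due to Monod, does make one.

We consider a product $G=G_1\times\cdots\times G_n$ of $n\geq 2$ locally compact $\sigma$-compact groups and write $g_i$ for the coordinates of $g\in G$. A lattice $\Gamma<G$ is \emph{irreducible} when it has dense image in every $G_i$. All actions on metric spaces are by isometries. The role of Zariski-density is played by the following notion from~\cite{Monod}.

\begin{defi}
An action of a group $\Gamma$ on a \cat0 space $X$ is \emph{reduced} if every unbounded closed convex set $Y\se X$ that lies at finite Hausdorff distance from each of its translates $\gamma Y$ is equal to $X$.
\end{defi}

\begin{thm}[{Monod~\cite[Theorems 6 and 7]{Monod}}]
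\label{thm_Monod}
Let $\Gamma<G$ be an irreducible lattice that is uniform, or square-integrable and weakly cocompact. Let $X$ be a complete \cat0 space not isometric to any $\R^d$. Then every reduced $\Gamma$-action on $X$ with unbounded orbits extends to a continuous $G$-action.
\end{thm}

Square-integrability asks that $\Gamma$ be finitely generated and that the word length of a return cocycle be in $L^2(G/\Gamma)$. Weak cocompactness asks that $L^2_0(G/\Gamma)$ have a spectral gap. The first condition makes it possible to induce the action to a space of $L^2$ maps, and the second controls the behaviour of that space at infinity.

Our purpose is to dispense with both. Call a $\Gamma$-action on $X$ \emph{square-integrable} if there is a measurable map $f:G\to X$ with $f(g\gamma^{-1})=\gamma f(g)$ such that, for each $h\in G$, the function $g\mapsto d(f(h^{-1}g),f(g))$ lies in $L^2(G/\Gamma)$. All actions of uniform or square-integrable lattices have this property~\cite[\S5.4 and Lemma~B2]{Monod}.

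\begin{thm}
\label{thm_main}
Let $\Gamma<G=G_1\times\cdots\times G_n$ be \textbf{any} irreducible lattice. Let $X$ be a complete \cat0 space, not isometric to any $\R^d$, with a reduced $\Gamma$-action having unbounded orbits. Assume that at least one of the following holds:

\smallskip
\textup{(a)} the boundary $\p X$ is non-empty;

\textup{(b)} $G$ is second countable and the action is square-integrable.

\smallskip\noindent
Then for some $i$ there is a continuous $G_i$-action on $X$ such that every $\gamma\in\Gamma$ acts as its coordinate $\gamma_i$.
\end{thm}

The main case is~(a). It assumes no integrability, no spectral gap and no finite generation, and $X$ may be infinite-dimensional. The condition $\p X\neq\varnothing$ holds for instance if $X$ is proper or has a hyperbolic isometry. Case~(b) contains Theorem~\ref{thm_Monod}, since uniform lattices reduce at once to second countable groups (Section~\ref{sec_reduction}). Euclidean spaces must be excluded even for uniform lattices~\cite[\S6.5]{Monod}.

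In finite dimension neither alternative needs to be assumed. An action is \emph{minimal} if it preserves no non-empty closed convex proper subset. A space has \emph{finite telescopic dimension} if its asymptotic cones have bounded geometric dimension; this covers finite-dimensional and Gromov-hyperbolic \cat0 spaces.

\begin{cor}
\label{cor_finite}
Let $\Gamma<G$ be any irreducible lattice. Let $X$ be a complete \cat0 space without Euclidean factor, which either has finite telescopic dimension, or is proper with finite-dimensional Tits boundary.

Then every minimal $\Gamma$-action on $X$ without fixed point in $\p X$ extends to a continuous $G$-action.
\end{cor}

For lattices as in Theorem~\ref{thm_Monod}, this is due to Caprace--Monod~\cite[Theorem~8.4]{CM} in the proper case and to Caprace--Lytchak~\cite[Corollary~1.9]{CL} in the other. Appendix~A draws from Theorem~\ref{thm_main} a commensurator superrigidity theorem for arbitrary lattices.

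\subsection{Convex functions}
The geometric input is that, for countable groups, reduced actions obey a strong finiteness principle.

\begin{thm}
\label{thm_coercive}
Let $\Gamma$ be a countable group with a reduced action on a complete \cat0 space $X$, and let $o\in X$. For every non-constant convex Lipschitz function $b$ on $X$ there are a finite set $S\se\Gamma$ and constants $\delta>0$, $C$ such that
$$\max_{s\in S}\, b(sx)\ \geq\ \delta\, d(x,o)-C\qquad\forall\,x\in X.$$
\end{thm}

Taking for $b$ a linear form, one sees for example that no countable group has a reduced action on an infinite-dimensional Hilbert space.

\subsection{Comments}
One would like Theorem~\ref{thm_main} to hold with neither~(a) nor~(b). \emph{We do not prove this}: the case of an action that is not square-integrable, on a space with empty boundary, is left open. We do not know whether that case can occur. Likewise, for general proper spaces we obtain the boundary superrigidity of~\cite[Theorem~2]{Monod} only for square-integrable actions (Appendix~B).

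\medskip
\textbf{Related results.~}Theorem~\ref{thm_Monod} has a linear predecessor in the work of Shalom~\cite{Shalom}. It was extended to uniformly convex Busemann spaces by Gelander--Karlsson--Margulis~\cite{GKM}, again under integrability assumptions. Superrigidity for arbitrary lattices was known for special targets, by means of boundary maps or bounded cohomology. This includes negatively curved spaces (Burger--Mozes~\cite{BM} for commensurators, Monod--Shalom~\cite{MS} for products), finite-dimensional cube complexes (Chatterji--Fern\'os--Iozzi~\cite{CFI}) and algebraic groups (Bader--Furman~\cite{BF}). For recent results on median spaces, see Chatterji--Messaci~\cite{CMe}.

\medskip
\textbf{On the use of previous work.~}Translating by one factor does not change the displacement under the other factors. This observation drives Monod's splitting theorem, and its use in measure is in the spirit of Popa's spectral gap argument~\cite{Popa}. The compact space of convex functions appears in~\cite{AB} and~\cite{CL}. Proposition~\ref{prop_measure} is akin to the Moore--Schmidt criterion for coboundaries~\cite{MoS}. Appendix~B combines energy minimization, as in~\cite{GKM}, with the evaluation argument of~\cite[\S6]{Monod}. Corollary~\ref{cor_finite} rests on the structure theory of~\cite{CM}, \cite{CL} and~\cite{BDL}.

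\section{Informal Sketch of the Argument}

Take any measurable $\Gamma$-equivariant map $f:G\to X$. Since $\Gamma$ has unbounded orbits, there are elements $h_k$ of one factor $G_i$ such that $h_kf$ is far from $f$ on a definite proportion of $G/\Gamma$. An element of another factor moves $h_kf$ by an amount whose distribution does not depend on $k$. That distribution may have no moments. But seen from a fixed point of $X$, a bounded motion of a very distant point is invisible. So the normalized distance functions to $h_kf$ become invariant under the other factors. Being $1$-Lipschitz, they can always be integrated. In the limit we get a convex function $b$ on $X$ such that $b\circ\gamma-b$ has small Lipschitz constant whenever $\gamma_i$ is close to the identity.

By Theorem~\ref{thm_coercive}, finitely many translates of $b$ form a map from $X$ to a finite-dimensional vector space that detects large distances. Elements $\gamma$ with $\gamma_i$ small act almost by translations in these coordinates. If they had unbounded orbits, we would find a precompact $\Gamma$-orbit of directions at infinity, and averaging over it would produce an affine horofunction. This is impossible when $\p X\neq\varnothing$ and $X$ is not Euclidean. So these elements have bounded orbits, and a circumcentre argument extends the action to $G_i$.

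\section{Geometric Preliminaries}

\subsection{}
Throughout, $X$ is a complete \cat0 space and $o\in X$ is a base point; see~\cite{BH} for the basic facts. We use two standard quadrilateral inequalities~\cite[Proposition~2.4 and Corollary~2.5]{Sturm}. For all $x,p,q\in X$,
\begin{equation}
\label{eq_quad}
\big|d^2(x,p)-d^2(o,p)-d^2(x,q)+d^2(o,q)\big|\ \leq\ 2\,d(x,o)\,d(p,q).
\end{equation}
If $x''$ and $y''$ are the midpoints of $[x,x']$ and $[y,y']$, then
\begin{equation}
\label{eq_mid}
d^2(x'',y'')\ \leq\ \tfrac12 d^2(x,y)+\tfrac12 d^2(x',y')-\tfrac14\big(d(x,x')-d(y,y')\big)^2.
\end{equation}
If $A\se A'$ are non-empty bounded sets with circumcentres $c,c'$ and circumradii $r,r'$, then the \cat0 inequality at the midpoint of $[c,c']$ gives
\begin{equation}
\label{eq_circ}
d^2(c,c')\ \leq\ 2\,({r'}^2-r^2).
\end{equation}
In particular, a decreasing sequence of non-empty bounded closed convex sets has a common point; compare~\cite[Lemma~11 and Theorem~14]{Monod}.

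\subsection{}
We denote by $\lip(u)$ the Lipschitz constant of a map $u$. For $u:X\to\R$ we put $\bar u=u-u(o)$. Given $r\geq0$ and $p\in X$, the function
$$N_{r,p}(x)=\sqrt{r^2+d^2(x,p)}$$
is convex and $1$-Lipschitz. Whenever $N_{r,p}(o)>0$, we have
\begin{equation}
\label{eq_far}
\big|\bar N_{r,p}(x)-\bar N_{r,q}(x)\big|\ \leq\ \frac{4\,d(x,o)\,d(p,q)}{N_{r,p}(o)}.
\end{equation}
Indeed, we may assume $x\neq o$. Write $\bar N_{r,p}(x)=A_p/T_p$ with $A_p=d^2(x,p)-d^2(o,p)$ and $T_p=N_{r,p}(x)+N_{r,p}(o)$. Then
$$T_p\,\big|A_p/T_p-A_q/T_q\big|\ \leq\ |A_p-A_q|+|A_q/T_q|\cdot|T_p-T_q|.$$
The first term is bounded by~(\ref{eq_quad}). For the second, use $|A_q/T_q|\leq d(x,o)$ and $|T_p-T_q|\leq2d(p,q)$.

\subsection{}
Suppose that $X$ is separable. The set $\C$ of convex $1$-Lipschitz functions vanishing at $o$ is compact and metrizable for pointwise convergence. By a \emph{horofunction} we mean a limit in $\C$ of functions $\bar N_{0,y_k}$ with $d(o,y_k)\to\infty$. In a non-proper space, a horofunction can be constant.

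A function is \emph{affine} if it is so along every geodesic; constants count as affine. Choose a dense sequence $(x_m,y_m)_{m\geq1}$ in $X\times X$, let $z_m$ be the midpoint of $[x_m,y_m]$, and set
$$\kappa(u)=\sum_{m\geq1}2^{-m}\,\frac{u(x_m)+u(y_m)-2u(z_m)}{1+d(x_m,y_m)}\qquad(u\in\C).$$
The functional $\kappa$ is continuous and non-negative, and it commutes with averages. It vanishes exactly on the affine functions.

\begin{lemma}
\label{lem_kappa}
If no horofunction is affine, then there is $\kappa_0>0$ such that $\kappa(\bar N_{k,p})\geq\kappa_0$ for all large enough $k$ and all $p$ with $d(o,p)\geq k$.
\end{lemma}

\begin{proof}
Otherwise $\kappa(\bar N_{k,p})\to0$ along a sequence of pairs $(k,p)$ with $d(o,p)\geq k\to\infty$. After extraction, $\bar N_{0,p}$ tends to a horofunction $\eta$ and $d(o,p)/N_{k,p}(o)$ tends to some $w\geq1/\sqrt2$. Since
$$\bar N_{k,p}(x)=\bar N_{0,p}(x)\,\frac{d(x,p)+d(o,p)}{N_{k,p}(x)+N_{k,p}(o)},$$
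the functions $\bar N_{k,p}$ tend to $w\eta$. Thus $\kappa(\eta)=0$, a contradiction.
\end{proof}

\section{Reduced Actions and Convex Functions}

In this section, $\Gamma$ is any countable group with a reduced action on $X$.

\subsection{}
We begin with the finiteness principle.

\begin{proof}[Proof of Theorem~\ref{thm_coercive}]
The statement does not depend on $o$ and is unchanged if we add a constant to $b$. So we may assume $b(o)=0$ and fix $\epsi$ with $0<\epsi<\sup b$. Choose a symmetric subadditive function $\ell:\Gamma\to\R_+$ with finite sublevel sets, such that $\ell(e)=0$ and $\ell(\gamma)\geq d(\gamma o,o)$. A word length for which the generators have large enough weights will do.

Suppose that the conclusion fails. Then for every integer $k\geq1$ there is $y_k\in X$ with $D_k=d(o,y_k)\geq k$ and
$$b(\gamma y_k)\ \leq\ \epsi D_k/k\qquad\text{whenever }\ell(\gamma)\leq k.$$
(Taking $C$ large forces $D_k$ to be large, because $b$ is bounded on bounded sets.) For $\gamma\in\Gamma$, put
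$$t_{k,\gamma}=\max\{0,k-\ell(\gamma)\}/D_k\ \in[0,1].$$
Let $z_{k,\gamma}$ be the point of $[o,\gamma y_k]$ at distance $t_{k,\gamma}\,d(o,\gamma y_k)$ from $o$, and let $Y$ be the closed convex hull of all the points $z_{k,\gamma}$. By convexity $b(z_{k,\gamma})\leq\epsi$, so $b\leq\epsi$ on $Y$ and hence $Y\neq X$. Moreover $Y$ is unbounded, since $d(o,z_{k,e})=k$.

Now let $s\in\Gamma$. Comparing the segments $[so,s\gamma y_k]$ and $[o,s\gamma y_k]$, we find
$$d(sz_{k,\gamma},z_{k,s\gamma})\ \leq\ d(so,o)+|t_{k,\gamma}-t_{k,s\gamma}|\cdot d(o,s\gamma y_k).$$
The last term vanishes unless $\ell(s\gamma)\leq k+\ell(s)$. In that case it is at most
$$\frac{\ell(s)}{D_k}\big(D_k+k+\ell(s)\big)\ \leq\ \ell(s)\big(2+\ell(s)\big).$$
Closed neighbourhoods of $Y$ are convex, so $sY$ lies within $\ell(s)(3+\ell(s))$ of $Y$. Applying this to $s^{-1}$ as well, we see that $Y$ and $sY$ are at finite Hausdorff distance. This is impossible for a reduced action.
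\end{proof}

\subsection{}
Assume in addition, until the end of this section, that $\Gamma$ has unbounded orbits. Then $X$ is the closed convex hull of any orbit. Thus the action is minimal and $X$ is separable.

\begin{lemma}
\label{lem_const}
A convex Lipschitz function $b$ on $X$ is constant in each of the following cases:

\textup{(i)} $b$ is bounded above;

\textup{(ii)} $b\circ\gamma-b$ is constant for every $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Case~(i) is immediate from Theorem~\ref{thm_coercive}, as $X$ is unbounded. In case~(ii), if $b$ is not constant, the theorem gives $b\geq\delta\, d(\cdot,o)-C'$ for some $C'$. Then $\inf b$ is finite, which forces $b\circ\gamma=b$ for all $\gamma$. The sublevel sets of $b$ are therefore invariant and bounded, a contradiction.
\end{proof}

\begin{prop}
\label{prop_affine}
Suppose that $X$ admits a non-constant affine Lipschitz function, or a non-trivial isometry with bounded displacement. Then $X$ is isometric to some $\R^d$.
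\end{prop}

\begin{proof}
Displacement functions are convex and Lipschitz. By Lemma~\ref{lem_const}, an isometry with bounded displacement is thus a Clifford translation. If it is non-trivial, then $X$ splits off a line~\cite[II.6.15]{BH}. So in both cases there is a non-constant affine Lipschitz function $a$. Put $L_s=a^{-1}(s)$ for $s\in\R$.

Theorem~\ref{thm_coercive}, applied to $a$ and to $-a$, provides $\delta>0$ and sequences $y_k^\pm$ going to infinity with $\pm a(y_k^\pm)\geq\delta\, d(o,y_k^\pm)$. Following the segments $[x,y_k^\pm]$, we see that every $L_s$ is non-empty and that
$$\ro(x,t):=d(x,L_{a(x)+t})\ \leq\ |t|/\delta\qquad\forall\,x\in X,\ t\in\R.$$
Hence $d(x,L_s)$ is Lipschitz in $(x,s)$, and $\ro$ is Lipschitz. Since $a$ is affine and the metric is convex, $\ro$ is convex on $X\times\R$. By Lemma~\ref{lem_const}(i), $\ro(x,t)=\ro(t)$ does not depend on $x$. This function of $t$ is even, convex and subadditive, and it vanishes only at $0$. Hence it is a positive multiple of $|t|$. After rescaling $a$, we may assume $\ro(t)=|t|$; in particular $a$ is $1$-Lipschitz.

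Let $\sigma_x(s)$ be the projection of $x$ to the closed convex set $L_s$. If $s$ lies between $a(x)$ and $s'$, then the point of $[x,\sigma_x(s')]$ at level $s$ is at distance $|s-a(x)|$ from $x$, so it equals $\sigma_x(s)$. As $a$ is $1$-Lipschitz, it follows that $\sigma_x$ is a geodesic line through $x$. Projections do not increase distances, so $d(\sigma_x(s),\sigma_{x'}(s))\leq d(x,x')$ for all $s$. Thus $X$ is a union of parallel lines and splits off a line~\cite[II.2.14]{BH}.

The canonical splitting $X=X'\times V$, where $V$ is the maximal Hilbert factor, is preserved by all isometries~\cite[II.6.15]{BH}, and we have shown $V\neq0$. A fibre $\{x'\}\times V$ is at finite Hausdorff distance from its translates, so $X=V$. Finally, let $S$ be the set given by Theorem~\ref{thm_coercive} for $a$. The functions $a\circ s$ with $s\in S$ are all constant on an affine subspace of codimension at most $|S|$. That subspace must be bounded, whence $\dim V\leq|S|$.
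\end{proof}

The next statement is the only place where assumption~(a) of Theorem~\ref{thm_main} is used.

\begin{prop}
\label{prop_horo}
If $\p X\neq\varnothing$ and $X$ is not isometric to any $\R^d$, then no horofunction of $X$ is affine.
\end{prop}

\begin{proof}
By Proposition~\ref{prop_affine}, we only have to exclude that $\eta_k=\bar N_{0,y_k}$ tends to zero for some sequence with $D_k=d(o,y_k)\to\infty$. Suppose that it does, and fix $r>0$. For $k$ large, let $z_k\in[o,y_k]$ be at distance $r$ from $o$ and put $t=r/D_k$. For any $x\in X$, the \cat0 inequality gives
\begin{align*}
d^2(z_k,x)\ &\leq\ (1-t)\,d^2(o,x)+t\,\big(D_k+\eta_k(x)\big)^2-t(1-t)D_k^2\\
&=\ (1-t)\,d^2(o,x)+r^2+2r\,\eta_k(x)+t\,\eta_k(x)^2.
\end{align*}
Hence $\limsup_k d^2(z_k,x)\leq d^2(o,x)+r^2$.

Let $\sigma$ be a geodesic ray. Its Busemann function $b$ is the decreasing limit of $d(\cdot,\sigma(T))-T$ as $T\to\infty$. For $s\in\Gamma$, taking $x=s^{-1}\sigma(T)$ above yields
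$$\limsup_k\, b(sz_k)\ \leq\ \sqrt{d^2(so,\sigma(T))+r^2}-T.$$
The right hand side tends to $b(so)$ as $T\to\infty$. Theorem~\ref{thm_coercive}, applied to $b$, now gives $\delta r-C\leq\max_{s\in S}b(so)$. This is absurd, since $r$ was arbitrary.
\end{proof}

\section{Induction Without Integrability}
\label{sec_induction}

\subsection{}
\label{sec_notation}
In this section $G=G_1\times\cdots\times G_n$ is second countable and $\Gamma<G$ is a lattice acting on $X$. The group $G$ and its factors are then unimodular. Let $\F\se G$ be a Borel fundamental domain for the right $\Gamma$-action. We normalize the Haar measure by $|\F|=1$ and also write $|\cdot|$ for the invariant probability measure on $G/\Gamma$. We put $G_i'=\prod_{j\neq i}G_j$.

A \emph{section} is a measurable map $f:G\to X$ such that $f(g\gamma^{-1})=\gamma f(g)$ for all $g\in G$ and $\gamma\in\Gamma$. The group $G$ acts on sections by $(hf)(g)=f(h^{-1}g)$. For two sections, $d(f,f')$ denotes the \emph{function} $g\mapsto d(f(g),f'(g))$, which descends to $G/\Gamma$.

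Until the end of the section, $f$ is the section that equals $o$ on $\F$.

\begin{prop}
\label{prop_measure}
If $\Gamma$ has unbounded orbits, then for every $R>0$ there is $h\in G$ with $\big|\{d(hf,f)>R\}\big|>1/10$.
\end{prop}

\begin{proof}
Suppose that this fails for some $R$. Given a finitely supported probability measure $\nu$ on $G$, define
$$P_\nu(g,x)=\nu\big\{h: d((hf)(g),x)\leq R\big\},\qquad M_\nu(g)=\sup_{x\in\Gamma o}P_\nu(g,x).$$
Then $M_\nu$ is a Borel function on $G/\Gamma$; let $\Psi(\nu)\in[0,1]$ be its integral. For $a\in G$, the left translate $a\nu$ satisfies $P_{a\nu}(g,x)=P_\nu(a^{-1}g,x)$, so that $\Psi(a\nu)=\Psi(\nu)$.

Let $\epsi>0$ and choose $\nu$ with $\Psi(\nu)\leq\inf\Psi+\epsi$. For every $a\in G$, the function
$$\Delta_a(g)=\tfrac12M_\nu(g)+\tfrac12M_\nu(a^{-1}g)-M_{(\nu+a\nu)/2}(g)$$
is non-negative, and its integral over $G/\Gamma$ is at most $\epsi$.

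Consider the right $\Gamma$-invariant set $A=\{g:P_\nu(g,f(g))\geq3/4\}$. By our assumption, $1-P_\nu(g,f(g))$ has integral at most $1/10$ over $G/\Gamma$. Hence $|A\cap\F|\geq3/5$. We claim that
\begin{equation}
\label{eq_defect}
g,\ a^{-1}g\in A\quad\text{and}\quad d(f(g),f(a^{-1}g))>4R\qquad\Longrightarrow\qquad\Delta_a(g)\geq\tfrac14.
\end{equation}
Indeed, any point $x$ is at distance more than $2R$ from $f(g')$ for at least one $g'\in\{g,a^{-1}g\}$. The closed $R$-balls around $x$ and $f(g')$ are then disjoint, so $P_\nu(g',x)\leq1/4\leq M_\nu(g')-1/2$. This proves~(\ref{eq_defect}).

Fix, independently of $\epsi$, a compact set $K\se\F$ with $|K|\geq9/10$ and an element $\gamma\in\Gamma$ with $d(\gamma o,o)>4R$. Then $|A\cap K|\geq1/2$. If $g,g'\in A\cap K$ and $a=g\gamma{g'}^{-1}$, then $a^{-1}g=g'\gamma^{-1}$ lies in $A$, while $f(g)=o$ and $f(a^{-1}g)=\gamma o$. So~(\ref{eq_defect}) applies. By unimodularity, the map $g'\mapsto g\gamma{g'}^{-1}$ preserves the Haar measure. Therefore
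$$\frac1{16}\ \leq\ \int_{K\gamma K^{-1}}\int_\F\Delta_a(g)\dd g\dd a\ \leq\ \epsi\,|K\gamma K^{-1}|,$$
which is false for $\epsi$ small enough.
\end{proof}

\subsection{}
For an identity neighbourhood $U\se G_i$, we write $\Gamma_U=\{\gamma\in\Gamma:\gamma_i\in U\}$. A limit ``as $\gamma_i\to e$'' is taken along the filter generated by these sets. The other coordinates of $\gamma$ are thus unrestricted.

\begin{thm}
\label{thm_function}
Suppose that $X$ is separable, that no horofunction of $X$ is affine, and that $\Gamma$ has unbounded orbits. Then there are an index $i$ and a non-constant function $b\in\C$ such that
$$\lip(b\circ\gamma-b)\longrightarrow0\qquad\text{as }\gamma_i\to e.$$
\end{thm}

\begin{proof}
For $h\in G$, the function $d(hf,f)$ is bounded by a sum of translates of the $n$ functions $d(h_jf,f)$. Apply Proposition~\ref{prop_measure} with $R=nk$ for $k=1,2,\ldots$ After extraction, we obtain an index $i$ and a sequence $(t_k)$ in $G_i$ with
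\begin{equation}
\label{eq_escape}
\big|\{d(t_kf,f)>k\}\big|\ \geq\ \frac1{10n}\qquad\forall\,k\geq1.
\end{equation}
Put $p_k=t_kf$ and $\beta_k(g,x)=\bar N_{k,p_k(g)}(x)$. Fix a free ultrafilter $\omega$ on the integers. For $\fhi\in L^1(G)$, define
$$B_\fhi(x)=\lim_\omega\int_G\fhi(g)\,\beta_k(g,x)\dd g.$$
This expression is linear in $\fhi$. It satisfies $\lip(B_\fhi)\leq\|\fhi\|_1$ and $B_\fhi(o)=0$, and it is convex in $x$ when $\fhi\geq0$. Let $b\in\C$ be the function $B_\fhi$ for $\fhi=\mathbf 1_\F$. Since $f=o$ on $\F$, Lemma~\ref{lem_kappa} and~(\ref{eq_escape}) give
$$\kappa(b)=\lim_\omega\int_\F\kappa\big(\beta_k(g,\cdot)\big)\dd g\ \geq\ \frac{\kappa_0}{10n}.$$
In particular, $b$ is not constant.

\smallskip
Next let $a\in G_i'$. It commutes with $t_k$, so $d(ap_k,p_k)$ is a translate of the finite function $d(af,f)$ and has the same distribution on $G/\Gamma$. By~(\ref{eq_far}),
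$$\big|\beta_k(a^{-1}g,x)-\beta_k(g,x)\big|\ \leq\ d(x,o)\,\min\Big\{2,\ \frac4k\,d(ap_k,p_k)(g)\Big\}.$$
The right hand side is a uniformly bounded sequence of functions on $G/\Gamma$ that tends to zero in measure. Its integral against $|\fhi|$ therefore tends to zero for every $\fhi\in L^1(G)$. It follows that, for each $x$, the element of $L^\infty(G)$ representing the functional $\fhi\mapsto B_\fhi(x)$ is $G_i'$-invariant. It is thus a function of $g_i$ alone. In other words, $B_\fhi$ depends only on the function $\fhi^\flat\in L^1(G_i)$ obtained by integrating $\fhi$ over $G_i'$. Replacing $\fhi$ by the product of $\fhi^\flat$ with a probability density on $G_i'$, we deduce
\begin{equation}
\label{eq_marginal}
\lip(B_\fhi)\ \leq\ \|\fhi^\flat\|_{L^1(G_i)}.
\end{equation}

\smallskip
Finally let $\gamma\in\Gamma$. The relation $\gamma^{-1}p_k(g)=p_k(g\gamma)$ gives
$$\beta_k(g,\gamma x)-\beta_k(g,\gamma o)=\beta_k(g\gamma,x).$$
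Hence $B_\fhi\circ\gamma$ differs from $B_{\fhi(\cdot\,\gamma^{-1})}$ by a constant. By unimodularity, $\fhi(\cdot\,\gamma^{-1})^\flat=\fhi^\flat(\cdot\,\gamma_i^{-1})$. For $\fhi=\mathbf 1_\F$, inequality~(\ref{eq_marginal}) now yields
$$\lip(b\circ\gamma-b)\ \leq\ \big\|\fhi^\flat(\cdot\,\gamma_i^{-1})-\fhi^\flat\big\|_{L^1(G_i)}.$$
This tends to zero as $\gamma_i\to e$, by continuity of translations in $L^1(G_i)$.
\end{proof}

\section{Superrigidity}

\subsection{}
\label{sec_reduction}
From now on $\Gamma<G$ is an irreducible lattice. It is countable, being discrete in a $\sigma$-compact group. By the Kakutani--Kodaira theorem, there are compact normal subgroups $K_i\lhd G_i$ such that each $G_i/K_i$ is second countable and $K_1\times\cdots\times K_n$ meets $\Gamma$ trivially; see~\cite[\S6.3]{Monod}. Then $\Gamma$ embeds as an irreducible lattice in $\prod_iG_i/K_i$. We may therefore assume that $G$ is second countable.

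We first reduce the extension problem to a question of boundedness.

\begin{lemma}
\label{lem_extend}
Suppose that $\Gamma$ acts minimally on $X$ and that $\Gamma_Uo$ is bounded for some identity neighbourhood $U\se G_i$. Then there is a continuous $G_i$-action on $X$ such that every $\gamma\in\Gamma$ acts as $\gamma_i$.
\end{lemma}

\begin{proof}
For identity neighbourhoods $V\se U$, let $c_V$ and $r_V$ be the circumcentre and circumradius of $\Gamma_Vo$. The net $(r_V)$ is non-increasing as $V$ shrinks. By~(\ref{eq_circ}), the net $(c_V)$ converges to some $c\in X$. If $W^2\se V$ and $\gamma\in\Gamma_W$, then $\gamma\Gamma_Wo\se\Gamma_Vo$, and hence
$$d^2(\gamma c_W,c_V)\leq2(r_V^2-r_W^2).$$
It follows that $\gamma c\to c$ as $\gamma_i\to e$.

The set of points $x$ such that $\gamma x\to x$ as $\gamma_i\to e$ is closed and convex. It is $\Gamma$-invariant because conjugations are continuous in $G_i$. It contains $c$, so by minimality it is all of $X$.

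Since $d(\gamma x,\gamma'x)=d(x,\gamma^{-1}\gamma'x)$ and $\Gamma$ has dense image in $G_i$, we can define $gx=\lim_{\gamma_i\to g}\gamma x$ for all $g\in G_i$ and $x\in X$. Passing to the limit shows that this is an isometric action, and that $\gamma_ix=\gamma x$ for $\gamma\in\Gamma$. It is continuous because $Vx$ lies in the closure of $\Gamma_Vx$ for every open identity neighbourhood $V$.
\end{proof}

\subsection{}
The boundedness comes from the function constructed in Section~\ref{sec_induction}.

\begin{prop}
\label{prop_bounded}
Suppose that the $\Gamma$-action is reduced with unbounded orbits, and that no horofunction of $X$ is affine. Let $b\in\C$ be non-constant, with $\lip(b\circ\gamma-b)\to0$ as $\gamma_i\to e$. Then $\Gamma_Uo$ is bounded for some identity neighbourhood $U\se G_i$.
\end{prop}

\begin{proof}
Let $S$ and $\delta$ be given by Theorem~\ref{thm_coercive}. Endow $\R^S$ with the supremum norm and define $u:X\to\R^S$ by $u(x)=(b(sx))_{s\in S}$. This map is $1$-Lipschitz, and there is a constant $C$ with
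$$\delta\, d(x,o)\ \leq\ \|u(x)-u(o)\|+C\qquad\forall\,x\in X.$$
For $\lambda\in\Gamma$ we have $b\circ s\lambda-b\circ s=(b\circ s\lambda s^{-1}-b)\circ s$. Hence there is an identity neighbourhood $V\se G_i$ such that $\lip(u\circ\lambda-u)\leq\delta/2$ for all $\lambda\in\Gamma_V$. For such $\lambda$, applying the previous inequality to $\lambda^{-1}x$ gives
\begin{equation}
\label{eq_coord}
\frac\delta2\,d(x,\lambda o)\ \leq\ \|u(x)-u(\lambda o)\|+C\qquad\forall\,x\in X.
\end{equation}

Suppose that the proposition fails. Then there is a sequence $(\lambda_k)$ in $\Gamma$ whose $i$-th coordinates tend to $e$ and such that $R_k=d(o,\lambda_ko)\to\infty$. Put $y_k=\lambda_ko$ and fix a free ultrafilter $\omega$. For $\gamma,\gamma'\in\Gamma$, define
$$D(\gamma,\gamma')=\lim_\omega\frac{d(\gamma y_k,\gamma'y_k)}{R_k},\qquad v(\gamma)=\lim_\omega\frac{u(\gamma y_k)}{R_k}.$$
Then $D$ is a left-invariant pseudo-metric on $\Gamma$, and $v$ ranges in the unit ball of $\R^S$. For fixed $\gamma$ and large $k$, the element $\gamma\lambda_k\gamma^{-1}$ lies in $\Gamma_V$. It sends $o$ to a point at distance $d(\gamma^{-1}o,o)$ from $\gamma y_k$. Thus~(\ref{eq_coord}) implies
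$$D(\gamma,\gamma')\ \leq\ \frac2\delta\,\|v(\gamma)-v(\gamma')\|.$$
As $S$ is finite, $(\Gamma,D)$ is totally bounded. Its separated completion $Q$ is a compact metric space on which $\Gamma$ acts isometrically with dense orbits. Since the isometry group of $Q$ is compact, $Q$ carries an invariant probability measure $\mu$, which necessarily has full support.

Now consider the horofunctions $\eta_\gamma=\lim_\omega\bar N_{0,\gamma y_k}$. By~(\ref{eq_far}),
$$|\eta_\gamma(x)-\eta_{\gamma'}(x)|\ \leq\ 4\,d(x,o)\,D(\gamma,\gamma').$$
So $\gamma\mapsto\eta_\gamma$ extends to a continuous map $q\mapsto\eta_q$ from $Q$ to $\C$. For all $\gamma\in\Gamma$ and $q\in Q$, the functions $\eta_{\gamma q}$ and $\eta_q\circ\gamma^{-1}$ differ by a constant. Therefore the average $\int_Q\eta_q\dd\mu(q)$ satisfies condition~(ii) of Lemma~\ref{lem_const}, and so it is constant. It follows that $\int_Q\kappa(\eta_q)\dd\mu(q)=0$. The integrand is continuous and non-negative, so it vanishes identically. Thus the horofunction $\eta_e$ is affine, a contradiction.
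\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}, case \textup{(a)}]
The action is minimal and $X$ is separable. By Proposition~\ref{prop_horo}, no horofunction is affine. Theorem~\ref{thm_function} provides an index $i$ and a function $b$ to which Proposition~\ref{prop_bounded} applies. We conclude with Lemma~\ref{lem_extend}.
\end{proof}

Case~(b) is proved in Appendix~B.

\subsection{}
For Corollary~\ref{cor_finite} we quote three facts. Let $X$ be a complete \cat0 space that has finite telescopic dimension, or is proper with finite-dimensional Tits boundary. Suppose that some group acts minimally on $X$ without fixed point in $\p X$, and that $X$ is not a point.

\smallskip
(1)~The space $X$ is the product of a Euclidean space and finitely many irreducible non-Euclidean spaces. Every isometry preserves this splitting, up to permuting the irreducible factors. See~\cite[Proposition~1.5 and Theorem~1.9]{CM} and~\cite[Proposition~6.1]{CL}.

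(2)~If $X$ is irreducible, then the action is reduced. See~\cite[\S3 and the proof of Theorem~8.4]{CM} and~\cite[Proposition~1.8(iii)]{CL}.

(3)~The boundary $\p X$ is non-empty. This is clear in the proper case, and is~\cite[Theorem~1.2]{BDL} in the other.

\begin{proof}[Proof of Corollary~\ref{cor_finite}]
We may assume that $X$ is not a point, and write $X=X_1\times\cdots\times X_m$ as in~(1). Each $\Gamma$-orbit of factors can be treated separately, so we assume that $\Gamma$ permutes the factors transitively. Let $\Gamma^1$ be the stabilizer of the first factor and let $\Gamma^0$ be the kernel of the permutation action. Both have finite index in $\Gamma$.

If $\Gamma^1$ preserves a closed convex subset of $X_1$, then $\Gamma$ preserves the product of its images in the factors $X_j$. If $\Gamma^1$ fixes a point of $\p X_1$, then $\Gamma$ fixes the diagonal direction determined by its images. So $\Gamma^1$ acts on $X_1$ minimally and without fixed point at infinity; in particular its orbits are unbounded. By~(2) and~(3), this action is reduced and $\p X_1\neq\varnothing$.

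The closure of the projection of $\Gamma^1$ to $G_i$ has finite index in $G_i$, hence is open. Moreover $\Gamma^1$ is an irreducible lattice in the product of these closures. By Theorem~\ref{thm_main}(a), there are an index $i$ and an identity neighbourhood $U\se G_i$ such that $\Gamma^1\cap\Gamma_U$ moves each point of $X_1$ within a bounded set. Conjugating by finitely many elements of $\Gamma$ and shrinking $U$, we find that $(\Gamma^0\cap\Gamma_U)o$ is bounded in $X$.

Choose an identity neighbourhood $V$ with $V^{-1}V\se U$. Then $\Gamma_V$ is covered by finitely many left translates of $\Gamma^0\cap\Gamma_U$. Hence $\Gamma_Vo$ is bounded, and Lemma~\ref{lem_extend} applies.
\end{proof}

\section*{Appendix~A: Commensurators of Arbitrary Lattices}

For \cat0 targets, commensurator superrigidity goes back to Margulis in the uniform case; see~\cite{GKM}. It is proved in~\cite[Appendix~A]{Monod} for lattices as in Theorem~\ref{thm_Monod}. For reduced actions we can allow any lattice, for instance a non-uniform tree lattice.

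\begin{thm}
Let $\Lambda$ be any lattice in a locally compact $\sigma$-compact group $H$. Let $\Gamma<H$ be a countable dense subgroup that contains and commensurates $\Lambda$. Let $X$ be a complete \cat0 space with $\p X\neq\varnothing$, not isometric to any $\R^d$.

Then every reduced $\Gamma$-action on $X$ for which $\Lambda$ has unbounded orbits extends to a continuous $H$-action.
\end{thm}

\begin{proof}
We use the usual passage to the Schlichting completion. Let $H'$ be the closure of the image of $\Gamma$ in the permutation group of $\Gamma/\Lambda$. Since $\Lambda$ has finite orbits in $\Gamma/\Lambda$, the stabilizer $U<H'$ of the trivial coset is compact and open. So $H'$ is locally compact and second countable.

Embed $\Gamma$ diagonally in $H\times H'$. Then $\Gamma\cap(H\times U)=\Lambda$ is a lattice in the open subgroup $H\times U$, and $(H\times U)\Gamma=H\times H'$. Hence $\Gamma$ is a lattice in $H\times H'$, and both its projections are dense. By Theorem~\ref{thm_main}(a), the action extends continuously to $H$ or to $H'$. The second case is excluded, because $\Lambda$ maps into the compact group $U$.
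\end{proof}

\section*{Appendix~B: Square-Integrable Actions}

We show that weak cocompactness can be omitted whatever the boundary of $X$. The idea is to minimize an energy over \emph{all} sections, and to form a space of $L^2$ maps only afterwards. We keep the general notation of Section~\ref{sec_notation}, and identify sections that agree almost everywhere.

An action of the countable group $\Gamma$ is \emph{non-evanescent} if there are a finite set $S\se\Gamma$ and constants $\delta>0$, $C$ with
\begin{equation}
\label{eq_noneva}
\max_{s\in S}\,d(sx,x)\ \geq\ \delta\, d(x,o)-C\qquad\forall\,x\in X.
\end{equation}
This agrees with Monod's definition, by~\cite[Lemma~25 and Proposition~29]{Monod}.

\begin{thm}
\label{thm_L2}
Let $G$ be second countable and let $\Gamma<G$ be an irreducible lattice. Consider a non-evanescent square-integrable $\Gamma$-action with unbounded orbits on a complete separable \cat0 space $X$.

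Then for some $i$ there are an unbounded complete \cat0 space $Z$ with a continuous $G_i$-action, and an isometric embedding $\psi:Z\to X$, such that
$$\sup_{z\in Z}\,d\big(\gamma\psi(z),\psi(\gamma_iz)\big)<\infty\qquad\forall\,\gamma\in\Gamma.$$
\end{thm}

\begin{proof}
Let $f_0$ be a section witnessing square-integrability. The function $h\mapsto\|d(hf_0,f_0)\|_2$ is finite, measurable, symmetric and subadditive, hence locally bounded. We can therefore choose probability measures $\mu_j$ on $G_j$, with continuous positive densities, such that the energies
$$E_j(f)=\int_{G_j}\|d(hf,f)\|_2^2\dd\mu_j(h),\qquad E=E_1+\cdots+E_n$$
are finite at $f_0$. These functionals are defined on all sections, with values in $[0,\infty]$. They are convex along pointwise geodesics. By Fatou's lemma, they are lower semi-continuous for almost everywhere convergence.

\smallskip
\emph{Step 1: $E$ attains its minimum.} Let $K\se G$ be compact of positive measure. We have $\|d(hf,f)\|_2\leq\sum_j\|d(h_jf,f)\|_2$, and the map $K\to G/\Gamma$ has bounded multiplicity. The substitution $g'=h^{-1}g$ thus gives a constant $C_K$ with
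$$\int_K\int_Kd^2(f(g),f(g'))\dd g\dd g'\ \leq\ C_KE(f)$$
for every section $f$. For $s\in S$, we have
$$d(sf(g),f(g))\ \leq\ d(f(g),f(g'))+d(f(g's^{-1}),f(g)).$$
Square this, integrate over $g,g'\in K$, and apply the previous estimate to $K\cup KS^{-1}$. Together with~(\ref{eq_noneva}), this yields a constant $C'_K$ such that
$$\int_Kd^2(f(g),o)\dd g\ \leq\ C'_K\big(1+E(f)\big).$$
Exhausting $G$ by compact sets, we find a positive integrable weight $w$ on $\F$ such that the sublevel sets of $E$ are bounded in the complete \cat0 space $L^2(\F,w;X)$. They are also closed and convex. So the sets $\{E\leq\inf E+1/k\}$ have a common point. From now on, $f$ denotes such a minimizer.

\smallskip
\emph{Step 2: $f$ minimizes each $E_j$.} Let $Y$ be the set of sections $y$ with $d(y,f)\in L^2(G/\Gamma)$, endowed with the metric $d_Y(y,y')=\|d(y,y')\|_2$. This is a complete separable \cat0 space whose geodesics are the pointwise ones; compare~\cite[\S5]{Monod}. The elements $h\in G_j$ with $hf\in Y$ form a subgroup, which is conull since $E_j(f)<\infty$. It is thus all of $G_j$. So $G$ acts isometrically on $Y$. The action is measurable, hence continuous~\cite[Lemma~12]{Monod}.

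On $Y$, the function $E_j$ is finite, convex and continuous, and it is invariant under $G_j'$. Let $\pi$ be the projection onto a non-empty sublevel set $\{E_j\leq t\}$ of $Y$. Then $\pi$ commutes with $G_j'$ and does not increase distances. Hence $E_l(\pi f)\leq E_l(f)$ for all $l\neq j$. Since $f$ minimizes $E$, it follows that $E_j(f)\leq E_j(\pi f)\leq t$. Thus $f$ minimizes $E_j$ on $Y$.

\smallskip
\emph{Step 3: pointwise rigidity.} Let $Z_i\se Y$ be the set of points that minimize $E_j$ on $Y$ for every $j\neq i$. It is closed, convex and $G_i$-invariant, and it contains $f$. Let $y,y'\in Z_i$, let $z$ be their midpoint, and let $j\neq i$. Then $E_j(z)=E_j(y)=E_j(y')$.

Apply~(\ref{eq_mid}) to the pairs $(y(g),y'(g))$ and $(y(h^{-1}g),y'(h^{-1}g))$, and integrate over $g\in G/\Gamma$ and $h\in G_j$. This shows that the function $d(y,y')$ is invariant under almost every $h\in G_j$, hence under $G_j$. Now $G_i'$ is ergodic on $G/\Gamma$, because $\Gamma$ has dense image in $G_i$. Therefore
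\begin{equation}
\label{eq_const}
d(y,y')=d_Y(y,y')\quad\text{a.e.}\qquad\forall\,y,y'\in Z_i.
\end{equation}
Similarly, we have $d(hz,z)\leq\frac12d(hy,y)+\frac12d(hy',y')$ pointwise. By strict convexity of the square, $d(hy,y)=d(hy',y')$ almost everywhere for almost every $h\in G_j$. By continuity of the action, this holds for every $h\in G_j$.

Take $y'=f$. For $h\in G_j$, both $f$ and $hf$ lie in $Z_j$, so $d(hf,f)$ is constant by~(\ref{eq_const}) for the index $j$. Combining the factors, we obtain for all $y\in Z_i$ and all $h\in G$
\begin{equation}
\label{eq_sup}
d(hy,y)\ \leq\ d_Y(h_iy,y)+\sum_{j\neq i}d_Y(h_jf,f)\quad\text{a.e.}
\end{equation}

\smallskip
\emph{Step 4: evaluation.} The right hand side of~(\ref{eq_sup}) is continuous in $h$ and vanishes at $h=e$. By Fubini's theorem, every $y\in Z_i$ thus has a continuous representative. For these representatives, equivariance, (\ref{eq_const}) and~(\ref{eq_sup}) hold everywhere. So $\psi_i(y)=y(e)$ defines an isometric embedding $Z_i\to X$.

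For $\gamma\in\Gamma$ we have $\gamma\psi_i(y)=y(\gamma^{-1})=(\gamma y)(e)$. Applying~(\ref{eq_sup}) to $\gamma_iy$ and $h=\gamma\gamma_i^{-1}$ gives
$$d\big(\gamma\psi_i(y),\psi_i(\gamma_iy)\big)\ \leq\ \sum_{j\neq i}d_Y(\gamma_jf,f),$$
which does not depend on $y$. Finally, $d(\gamma f(e),f(e))\leq\sum_jd_Y(\gamma_jf,f)$ and $\gamma_jf\in Z_j$. Since $\Gamma$ has unbounded orbits, at least one $Z_i$ is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}, case \textup{(b)}]
As before, $X$ is separable. Pick $\gamma\in\Gamma$ acting non-trivially. Its displacement function is unbounded by Proposition~\ref{prop_affine}. Applied to this function, Theorem~\ref{thm_coercive} gives~(\ref{eq_noneva}) for a finite set of conjugates of $\gamma$. So Theorem~\ref{thm_L2} applies.

The set $\psi(Z)$ is closed, convex and unbounded, and it lies at finite Hausdorff distance from its translates. Hence $\psi(Z)=X$, and $\psi$ transports the $G_i$-action to $X$. For each $\gamma\in\Gamma$, the isometries $\gamma$ and $\psi\gamma_i\psi^{-1}$ of $X$ differ by an isometry with bounded displacement. By Proposition~\ref{prop_affine}, they coincide.
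\end{proof}

\begin{rem*}
Suppose that $X$ is proper and that $\Gamma$ has no fixed point in $X\cup\p X$. The action is then non-evanescent~\cite[Proposition~27]{Monod}. If it is square-integrable, Theorem~\ref{thm_L2} provides the non-empty closed invariant set $\p\psi(Z)\se\p X$, on which the action extends continuously to $G_i$. Thus weak cocompactness can also be removed from the boundary superrigidity theorem of~\cite{Monod}.
\end{rem*}

\end{document}
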